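\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\title[A priori bounds and the size of Siegel disks]{A priori bounds for complex rotation numbers and the size of Siegel disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Marmi--Moussa--Yoccoz conjecture: the sum of the Brjuno function and the logarithm of the conformal radius of the quadratic Siegel disk is $1/2$-H\"older continuous. The same holds for unicritical polynomials of any degree. The proof rests on a priori bounds that are valid for complex rotation numbers. They imply that a polynomial with $N$ postcritical points lies at distance at least $c/N^2$ from the neutral parameters, and this estimate takes the place of hyperbolicity of renormalization. We also show that the $p/q$ satellite component contains a disk of radius $c/q^2$.
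\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{On the size of Siegel disks}
Fix $d\ge2$ and consider the family
\[
f_\tau(z)=e^{2\pi i\tau}\,\frac{(1+z)^d-1}{d},\qquad \tau\in\C .
\]
Up to affine conjugacy, these are the unicritical polynomials of degree $d$ with a marked fixed point of non-zero multiplier. When $d=2$, a linear change of coordinate of modulus $1/2$ turns $f_\tau$ into $e^{2\pi i\tau}z+z^2$.

For an irrational $\theta$ with convergents $p_n/q_n$, put $\beta_n=|q_n\theta-p_n|$ and $\beta_{-1}=1$. The \emph{Brjuno function} is
\[
B(\theta)=\sum_{n\ge0}\beta_{n-1}\log\frac{\beta_{n-1}}{\beta_n}.
\]
If it is finite, $\theta$ is a \emph{Brjuno number} and $f_\theta$ has a Siegel disk centered at $0$ \cite{Br71}. Denote its conformal radius by $r(\theta)$ and set
\[
\Upsilon(\theta)=\log r(\theta)+B(\theta).
\]

Both terms are unbounded on every interval. Yoccoz \cite{Y95} proved that their sum is bounded below. In 1997, Marmi, Moussa and Yoccoz \cite{MMY97} conjectured that for quadratic polynomials it is $1/2$-H\"older continuous. Buff and Ch\'eritat showed that it is bounded \cite{BC04} and extends continuously to $\R$ \cite{BC06}, and Ch\'eritat \cite{Ch08} showed that no exponent above $1/2$ is possible. Cheraghi and Ch\'eritat \cite{CC15} proved the conjecture on the set of rotation numbers all of whose partial quotients are large, a set of measure zero. To our knowledge, it has remained open beyond that set. Our main result settles it.

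\begin{thmx}[H\"older continuity]\label{thmA}
For every $d\ge2$ there is a constant $C$ such that all Brjuno numbers $\theta,\theta'$ satisfy
\[
|\Upsilon(\theta)-\Upsilon(\theta')|\le C\,|\theta-\theta'|^{1/2}.
\]
\end{thmx}

The conjecture is sometimes stated with the nearest integer continued fraction. The two Brjuno functions differ by a $1/2$-H\"older function \cite{MMY97}, so both versions follow.

Much is now known about \emph{a priori} bounds for rotation domains in the dynamical plane. For bounded type, they are due to Zhang \cite{Z11} for Siegel disks and to Lim \cite{Lim23} for Herman rings of the simplest configuration. For arbitrary rotation numbers, they are due to Dudko and Lyubich \cite{DL22} in degree two and to Dudko, Luo and Zhang \cite{DLZ26} for polynomials of Zakeri type. Sharp statements in parameter space are usually expected to need hyperbolicity of renormalization as well. This is the expectation behind the self-similarity conjecture that closes \cite{Lim23}, and the proof in \cite{CC15} uses the contraction of the Inou--Shishikura operator \cite{IS08}. Hyperbolicity is not yet available for all rotation numbers; see \cite{DLL26} for recent progress. We will do without it by letting the rotation number be complex.

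\subsection{On postcritically finite parameters}
The link between the dynamical plane and the parameter plane is the following estimate.

\begin{thmx}[Separation]\label{thmB}
There is a constant $c=c(d)>0$ such that if the postcritical set of $f_\tau$ is finite with $N$ points, then $|\im\tau|\ge c/N^2$.
\end{thmx}

In other words, the first $N$ points of the critical orbit move holomorphically over a strip of width $c/N^2$ about the real axis. Holomorphic motions over disks centered at rational parameters are also the basis of \cite{BC04,BC06}, where the Yoccoz inequality provides a radius of order $q^{-3}$ at $p/q$. The exponent $1/2$ in Theorem~\ref{thmA} requires a radius of order $q^{-2}$.

\begin{corx}[Satellite components]\label{corC}
There is a constant $c=c(d)>0$ such that for every rational $p/q$ in lowest terms, $f_\tau$ has an attracting cycle of period $q$ whenever $|\tau-p/q+ic/q^2|<c/q^2$.
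\end{corx}

The scale $q^{-2}$ was established along the convergents of periodic type numbers by Dudko, Lyubich and Selinger \cite{DLS20}, and for the limbs $1/q$ by Kapiamba \cite{Ka21}. We do not prove an upper bound for the size of limbs.

\subsection{Outline}
In Section \S\ref{sec:charts}, we attach to each convergent $p/q$, and to each complex $\tau$ within $O(q^{-2})$ of it, a maximal disk on which $q$ iterates of $f_\tau$ are close to rotations. We call it a chart. Charts play the role of the pseudo-Siegel disks of \cite{DL22}, but they are defined by an explicit quadratic differential. This differential is a M\"obius invariant version of the classical approximate Fatou form $dz/(G(z)-z)$; see \cite{CL22} for related forms.

Section \S\ref{sec:bounds} contains the \emph{a priori} bounds. Near the boundary of a chart, the postcritical set is present at the scale of the closest return, and $f^q_\tau$ is not close to the identity. Both facts are proved by letting the geometry degenerate. The second uses a counting lemma of Benjamini and Schramm \cite{BS01}.

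Theorem~\ref{thmB} is deduced in Section \S\ref{sec:separation} from a hyperbolic area estimate and the fixed point formula. In Section \S\ref{sec:varying}, we use it to show that the logarithm of the conformal radius of a chart is within $O(1/q)$ of a harmonic function of $\tau$. Section \S\ref{sec:crossing} compares consecutive charts when the partial quotient is large. In Section \S\ref{sec:holder}, gradient estimates for these harmonic functions are summed over all levels, in the spirit of \cite{MMY97,CC15}. No results from near-parabolic renormalization or pseudo-Siegel theory are used.

\section{Preliminaries}

\subsection{Levels}
Put $(p_{-1},q_{-1})=(1,0)$. A \emph{level} is a pair $(p'/q',p/q)=(p_{n-1}/q_{n-1},p_n/q_n)$ of consecutive convergents of some irrational number, with $n\ge0$. Its \emph{cylinder} is the closed interval between $p/q$ and $(p+p')/(q+q')$. Each rational is the second entry of two levels, whose cylinders lie on its two sides.

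Given a level and $\tau\in\C$, we write $f=f_\tau$ and
\[
\delta=\frac1q,\qquad \omega=q\tau-p,\qquad \eps=q'\tau-p',\qquad \alpha=q\omega,\qquad F=f^q,\qquad G=f^{q'}.
\]
Note that $q\eps=\pm1+q'\omega$. We call $\tau$ \emph{admissible} if
\[
|\omega|\le A\delta\qquad\text{and}\qquad|\eps|\ge\delta/A .
\]
Then $|\eps|\asymp\delta$, and $j\tau$ is within $A\delta$ of $jp/q$ for $0\le j<q$. We take $A=3$, except in one step of \S\ref{ss:proofB}. With this value, the admissible set contains the disk $|\alpha|\le1/2$ and the $\delta^2/10$-neighborhood of the cylinder.

\subsection{Univalent maps}
For a univalent map $\varphi$, set
\[
[\varphi](z,w)=\frac{\varphi'(z)\varphi'(w)(z-w)^2}{(\varphi(z)-\varphi(w))^2}.
\]
This quantity is multiplicative under composition and equals $1+O(|z-w|^2)$ near the diagonal. By the Koebe theorem, if $\varphi$ is univalent on a simply connected domain $\Omega\subsetneq\C$, then
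\begin{equation}\label{eq:cr}
[\varphi](z,w)=1+O\big(\dist_\Omega(z,w)^2\big)
\end{equation}
whenever the hyperbolic distance $\dist_\Omega(z,w)$ is bounded.

To a holomorphic map $H$ we associate the quadratic differential
\[
Q_H=\frac{H'(z)\,dz^2}{(H(z)-z)^2}.
\]
If $\varphi$ commutes with $H$, the chain rule gives
\begin{equation}\label{eq:pull}
\varphi^*Q_H=[\varphi](z,H(z))\,Q_H .
\end{equation}

Suppose that $\Omega$ contains $0$ and has conformal radius $e^R$ there. Its \emph{logarithmic coordinate} is the function $\zeta=\frac1{2\pi i}\log z+O(z)$, with values in $\C/\Z$, such that $e^{2\pi i\zeta}$ maps $\Omega$ conformally onto $\D(0,e^R)$. The \emph{depth} is $b=\im\zeta+R/2\pi$, extended by zero outside $\Omega$. The hyperbolic metric is $2\pi|d\zeta|/\sinh2\pi b$, and the Koebe theorem gives
\begin{equation}\label{eq:koebe}
\D\big(z,\ b(z)/2|\zeta'(z)|\big)\subset\Omega .
\end{equation}
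Let $v_H=\zeta\circ H-\zeta$, viewed as a function of $\zeta$. Applying \eqref{eq:cr} to the Riemann map, we see that wherever $|v_H|\le\min(b,1)/10$,
\begin{equation}\label{eq:QH}
Q_H=\frac{\pi^2(1+v_H')}{\sin^2\pi v_H}\Big(1+O\big(|v_H|^2/b^2\big)\Big)\,d\zeta^2 .
\end{equation}

Finally, a polynomial that is injective on a Jordan curve is injective inside it. Hence:
\begin{equation}\label{eq:fill}
\text{a branch of $f^{-n}$ that is single valued along a Jordan curve extends inside it.}
\end{equation}

\subsection{Setup and notation}
The parameter $\tau$ is always admissible for the level under discussion. We write $z_n=f^n(-1)$ and $P_n=\{z_1,\dots,z_n\}$, so $P_n$ is the set of critical values of $f^n$. Unless stated otherwise, $f^{-j}$ is the continuation of the branch that fixes $0$. The constants $c$, $C$ and those implicit in $O(\cdot)$ and $\asymp$ depend only on $d$, $A$, and constants fixed earlier. They never depend on the level or on $\tau$.

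\section{Rotation charts}\label{sec:charts}

Let $q_*$ be a large constant, to be chosen in the proof of Proposition~\ref{prop:chart}. Put
\[
Q=\frac{\sin^2\pi\eps}{\pi^2}\,Q_G\quad\text{if }q\ge q_*,\qquad\qquad Q=-\frac{dz^2}{4\pi^2z^2}\quad\text{if }q<q_* .
\]
In both cases $Q=-(1+O(z))\,dz^2/(4\pi^2z^2)$ near $0$. So there is a unique germ $\zeta=\frac1{2\pi i}\log z+O(z)$ with $d\zeta^2=Q$.

\begin{definition}
The \emph{chart} of the level is the largest simply connected domain $U\subset\C$ containing $0$ such that
\begin{enumerate}
\item[(i)] the logarithmic coordinate of $U$ extends the germ $\zeta$, and
\item[(ii)] the branches $f^{-j}$, $0\le j\le q$, extend to $U$.
\end{enumerate}
Its \emph{size} $R=R(\tau)$ is the logarithm of its conformal radius. We denote its depth by $b$ and put $\ell=\delta/|\zeta'|$.
\end{definition}

The chart omits the critical value, so $R\le C$. Properties (i) and (ii) persist on compact subdisks under perturbation of $\tau$, and they pass to limits by the Hurwitz theorem. Thus, for a fixed level, $R$ and $\zeta^{-1}$ depend continuously on $\tau$, and $\zeta$ depends holomorphically on $\tau$. In particular, $R$ is bounded when $q$ is bounded.

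\subsection{Near-rotation}

\begin{proposition}\label{prop:chart}
There is a constant $C_0$ such that on $\{b\ge C_0\delta\}$, the maps $f^j$ with $|j|\le3q$ are defined, take values in $U$, and satisfy
\begin{equation}\label{eq:rot}
\zeta\circ f^j=\zeta+j\tau+O(\delta^2/b),\qquad \frac{d(\zeta\circ f^j)}{d\zeta}=1+O(\delta^2/b^2).
\end{equation}
Moreover, $\zeta\circ G=\zeta+\eps+O(\delta^3/b^2)$.
\end{proposition}

\begin{proof}
Let $C_1$ be large, put $q_*=2C_1$, and assume first that $q\ge q_*$.

We claim that $G^{-1}$ moves $\zeta$ by less than $2|\eps|$ on $\{b\ge C_1\delta\}$. This is true near $0$. Suppose the weak inequality holds on $\{b\ge t\}$ for some $t\ge C_1\delta$, and let $b(z)=t$. The maps $\zeta^{-1}$ and $G^{-1}\circ\zeta^{-1}$ are univalent on the disk of radius $C_1\delta$ about $\zeta(z)$. By the Koebe theorem, both are nearly affine on the disk of radius $\sqrt{C_1}\,\delta$. On its upper half they differ by a displacement of size $O(\delta)$. Hence $(G^{-1})'(z)=1+O(C_1^{-1/2})$. Evaluating the identity $Q=d\zeta^2$ at $G^{-1}(z)$ now shows that the displacement at $z$ has modulus $(1+O(C_1^{-1/2}))|\eps|<2|\eps|$. The claim follows by continuity.

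It follows that $\dist_U(z,G(z))=O(\delta/\sinh2\pi b)$ on $\{b\ge2C_1\delta\}$. Let $\varphi=f^{-j}$ with $0\le j\le q$. By \eqref{eq:cr} and \eqref{eq:pull},
\[
\varphi^*Q=\big(1+O(\delta^2/\sinh^22\pi b)\big)\,Q .
\]
At $0$ we have $\zeta\circ\varphi-\zeta\to-j\tau$. Integrating along vertical lines starting at $0$ gives \eqref{eq:rot} for $\varphi$, as long as $\varphi(z)$ stays in $U$. Since $|\im j\tau|\le A\delta$, the estimate itself keeps $\varphi(z)$ in $U$ while $b\ge C\delta$. The other values of $j$ follow by inversion and composition. The last assertion is \eqref{eq:QH} for $H=G$, combined with $Q=d\zeta^2$.

If $q<q_*$, then $f^j(z)=e^{2\pi ij\tau}z(1+O(z))$ and $|z|\asymp e^{-2\pi b}$. All assertions hold after enlarging $C_0$.
\end{proof}

We enlarge $C_0$ so that $C_0\gg A$ and the two errors in \eqref{eq:rot} are below $\delta/100$ and $1/100$. On the $\zeta$-plane, $G$ and $F$ denote the lifts close to the translations by $\eps$ and $\omega$. When $q'=0$, this lift of $G$ is a deck translation. Put
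\[
v=\zeta\circ F-\zeta=\omega+O(\delta^2/b).
\]
Since $f^j$ commutes with $F$, for $b\ge2C_0\delta$ and $|j|\le q$ we have
\begin{equation}\label{eq:v}
v\circ f^j=\big(1+O(\delta^2/b^2)\big)\,v .
\end{equation}

\subsection{Comparing charts}

\begin{lemma}\label{lem:compare}
Let $\Omega\ni0$ be a simply connected domain with conformal radius $e^{R'}$, logarithmic coordinate $\xi$, and depth $b'$. Suppose that the branches $f^{-j}$, $0\le j\le q$, extend to $\Omega$, and that
\[
|\xi\circ f^j-\xi-j\tau|\le K\delta^2/b'\qquad\text{for }|j|\le q\text{ and }b'\ge K\delta .
\]
Then $R\ge R'-C(K)\delta$.
\end{lemma}

\begin{proof}
We may assume that $q$ is large in terms of $K$. By \eqref{eq:QH} and the Cauchy estimate, $Q/d\xi^2$ is close to $1$ on $\{b'\ge C\delta\}$ when $C=C(K)$ is large. So $\zeta$ extends injectively to this set, with $d\zeta/d\xi$ close to $1$. The integration in the previous proof gives $\zeta\circ f^{-j}=\zeta-j\tau+O(\delta)$ on $\{b'\ge2C\delta\}$.

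Thus $\zeta-\xi$ is Lipschitz in $\xi$ and changes by $O(\delta)$ under $f^{-j}$ for $0\le j<q$. These maps send a point of the circle $\{b'=2C\delta\}$ within $O(\delta)$ of every other point of it. So $\zeta-\xi$ has oscillation $O(\delta)$ on this circle. It vanishes at $0$, hence it is $O(\delta)$ inside the circle. The image of $\zeta$ therefore contains a half-cylinder $\{\im\zeta>-R'/2\pi+O(\delta)\}$, whose preimage satisfies (i) and (ii).
\end{proof}

\begin{corollary}\label{cor:compare}
\begin{enumerate}
\item If $\tau$ is admissible for two levels with denominators $q\le\tilde q\le Mq$, then their sizes satisfy $|R-\tilde R|\le C(M)\delta$.
\item If $\theta$ is a Brjuno number and $R_n(\theta)$ is the size at its $n$th level, then $R_n(\theta)\to\log r(\theta)$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply the lemma to the part of each chart of depth at least $C(M)\delta$. The hypothesis follows by composing \eqref{eq:rot}. For (2), applying the lemma to the Siegel disk gives $\liminf R_n\ge\log r$. Conversely, by \eqref{eq:rot} with $j=1$, any limit of the normalized Riemann maps of the charts is a univalent linearization of $f$. So $\limsup R_n\le\log r$.
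\end{proof}

\section{A priori bounds}\label{sec:bounds}

The aim of this section is the following theorem.

\begin{theorem}[A priori bounds]\label{thm:bounds}
For every $K$ there is an $L$ with the following properties. Suppose that $3C_0\delta\le b(z)\le K\delta$.
\begin{enumerate}
\item If $q\ge L$, the disk $\D(z,L\ell(z))$ contains two points of $P_{3q}$ at distance at least $\ell(z)/L$ from each other.
\item We have $|v|\ge\delta/L$ at some point within distance $\delta$ of $\zeta(z)$.
\end{enumerate}
\end{theorem}

\subsection{Maximality}
Both statements will come from the fact that a chart cannot be enlarged.

\begin{lemma}\label{lem:max}
For every $K$ there is an $L(K)$ such that if $2C_0\delta\le b(z)\le K\delta$, then $F^{-2}$ does not extend to $\D(z,L(K)\ell(z))$.
\end{lemma}

\begin{proof}
If $q<q_*$, a sufficiently large disk contains the critical value. Let $q\ge q_*$ and suppose that $F^{-2}$ extends to $\D(z,L\ell(z))$ with $L$ very large. Then so does every $f^{-j}$ with $j\le2q$.

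Put $w_i=f^{-i}(z)$ for $0\le i<q$. By the Koebe theorem and \eqref{eq:rot}, the image of the disk under $f^{-i}$ contains $D_i=\D(w_i,cL\ell(w_i))$. Hence the branches $f^{-j}=f^{-i-j}\circ f^i$, $j\le q$, extend to $D_i$.

Rescale so that $w_i=0$ and $\ell(w_i)=1$. As $L\to\infty$, the map $G^{-1}$, and hence $G$, approaches an affine map $az+a'$ with $|a|\asymp|a'|\asymp1$. So $Q/\delta^2$ approaches a multiple of $dz^2/((a-1)z+a')^2$. The natural coordinate of this differential has an entire inverse. Therefore, for large $L$, the map $\zeta^{-1}$ extends holomorphically to the disk of radius $(K+10A)\delta$ about $\zeta(w_i)$, with values in $D_i$.

These disks and their integer translates cover the strip $-\delta\le\im\zeta+R/2\pi\le0$. So $\zeta^{-1}$ extends to a map $\Psi$ on a larger half-cylinder with $\Psi^*Q=d\zeta^2$, and the maps $f^{-j}\circ\Psi$ extend with it.

The map $\Psi$ is injective. Indeed, if $\Psi(\zeta_1)=\Psi(\zeta_2)$, then $\Psi(\zeta_1+u)=\Psi(\zeta_2\pm u)$ for small $u$. With the plus sign, continuation to $u=+i\infty$ gives $\zeta_1=\zeta_2$ modulo $\Z$. With the minus sign, continuation to the midpoint of $\zeta_1$ and $\zeta_2$ gives a zero of $\Psi'$, which is impossible. This contradicts the maximality of $U$.
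\end{proof}

\subsection{Proof of Theorem~\ref{thm:bounds}}
We will use the following consequence of the Koebe theorem. Take a sequence of inverse branches that converges on a disk to a non-constant limit. Then their continuations converge along any path that stays a definite distance from the critical values.

\begin{proof}[Proof of (1)]
Otherwise there is a sequence of counterexamples with $q\to\infty$. Rescale so that $z=0$ and $\ell(z)=1$. Along a subsequence, $P_{3q}$ converges on compact sets to a set with at most one point. By Lemma~\ref{lem:max}, it has exactly one point $x$, and $x=\lim z_i$ for some indices $i\le2q$.

On the disk $\D(0,cC_0)$, the branch $F^{-1}$ is univalent and has displacement $O(A)$. Let $\varphi$ be a limit of it. Then $\varphi'(0)=1+O(A/C_0)$, and $\varphi$ continues along every path in $\C\setminus\{x\}$. We claim that $\varphi$ is single valued. This is clear if $|x|<cC_0$, so assume the contrary.

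Since $F(z_i)=z_{i+q}\in P_{3q}$, the Hurwitz theorem shows that $\varphi$ omits $x$. Thus
\[
h(u)=\varphi(x+e^u)-x
\]
is an entire function without zeros. As $\varphi$ is a limit of inverse branches, $h(u)=h(u')$ implies $u-u'\in2\pi i\Z$. In particular $h$ is univalent on all disks of radius $\pi$, so $h'/h$ is bounded by the Koebe theorem. Therefore $h(u)=h(0)e^{\nu u}$ for some $\nu\neq0$, and $1/\nu\in\Z$. On the other hand,
\[
\nu=\frac{-x\,\varphi'(0)}{\varphi(0)-x}=1+O(A/C_0).
\]
Hence $\nu=1$, which proves the claim.

So, far along the sequence, $F^{-1}$ is single valued on any given large circle. By \eqref{eq:fill} it extends inside, and its limit is entire and univalent, hence affine. Then $F^{-2}$ extends to arbitrarily large disks, contrary to Lemma~\ref{lem:max}.
\end{proof}

\begin{proof}[Proof of (2)]
Otherwise there is a sequence of counterexamples in which $v/\delta\to0$ on the disk of radius $\delta$ about $\zeta(z)$. Since $F$ is never the identity, compactness forces $q\to\infty$. By \eqref{eq:v}, we also have $v/\delta\to0$ on the $\zeta$-disks of radius $\delta/2$ about the points $f^{-j}(z)$, $0\le j<q$.

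Among these disks we can find $\asymp q$ disjoint ones, each containing $O(1)$ points of $P_{2q}$. In each of them, choose a point $w$ at $\zeta$-distance at least $2c\delta$ from $P_{2q}$ and from the boundary of the disk. Choose also a second point at $\zeta$-distance $c\delta$ from $w$. Let $X$ be the union of $P_{2q}$ and all the chosen points. Then $|X|=O(q)$, and the distance from each $w$ to the rest of $X$ is $\asymp\ell(w)$.

By Lemma~\ref{lem:BS}, there are constants $s_2,s_3,\dots$ such that the proportion of the points $w$ that are $(1/i,s_i)$-supported is at most $2^{-i}$. So some $w$ is not $(1/i,s_i)$-supported for any $i$. Rescale so that $w=0$ and $\ell(w)=1$, and let $X_\infty\subset\C$ be a subsequential limit of $X$. For each $i$, all but finitely many points of $X_\infty\cap\D(0,ci)$ lie in one disk of radius $C/i$. Hence $X_\infty$ has at most one accumulation point, and so it is countable.

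Choose a large circle that avoids $X_\infty$, and a path in $\C\setminus X_\infty$ joining it to a point near $0$. The branch $F^{-2}$ converges to the identity near $0$, and therefore along the path and around the circle. Two inverse branches that are both close to the identity on a disk have overlapping images, so they coincide. Thus $F^{-2}$ is eventually single valued on the circle, and by \eqref{eq:fill} it extends inside. This contradicts Lemma~\ref{lem:max}.
\end{proof}

\section{Separating postcritically finite parameters}\label{sec:separation}

\subsection{The renormalized map}\label{ss:renorm}
We first take the quotient by $G$, as in the renormalization of Douady, Ghys and Yoccoz \cite{Y95}. Suppose that $|\alpha|\le1/10$. Let $\sigma$ be a point of the $\zeta$-plane whose depth lies between $2C_0\delta$ and $C\delta$. Choose the sign so that
\[
\hat\eps:=\pm\eps=\delta(1+\kappa\alpha),\qquad \kappa\in\R,\quad|\kappa|=q'/q\le1,
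\]
and put
\[
\xi=\frac{\zeta-\sigma}{\hat\eps},\qquad \hat\alpha=\frac{\omega}{\hat\eps}=\frac{\alpha}{1+\kappa\alpha}.
\]
By Proposition~\ref{prop:chart}, the map $G^{\pm1}$ has the form $\xi+1+O((\im\xi)^{-2})$ on the cone $\{\im\xi>1+|\re\xi|/3\}$. Lemma~\ref{lem:fatou} provides a univalent coordinate $\Phi$ on a smaller cone such that, with $t=\im\Phi$,
\begin{equation}\label{eq:Phi}
\Phi\circ G^{\pm1}=\Phi+1,\qquad \Phi=\xi+O(1/t),\qquad d\Phi/d\xi=1+O(1/t^2).
\end{equation}

The displacement
\[
V=\Phi\circ F-\Phi=\big(1+O(1/t^2)\big)\,v/\hat\eps
\]
is invariant under $G$. So it is a holomorphic function of $u=e^{2\pi i\Phi}$ on a disk $|u|<u_0$, and $V(0)=\hat\alpha$. By \eqref{eq:rot} and Theorem~\ref{thm:bounds}(2), we can fix the constant $u_0$ so that
\begin{equation}\label{eq:V}
|V|\le\tfrac14\qquad\text{and}\qquad\max_{|u|\le u_0/2}|V|\ge c .
\end{equation}
The \emph{renormalized map} is $u\mapsto ue^{2\pi iV(u)}$. Its non-zero fixed points are the non-zero roots of $V$. They correspond to fixed points of $F$ in the chart, with the same multiplier $1+2\pi i\,uV'(u)\neq0$.

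\begin{lemma}\label{lem:horoball}
There is a constant $H\ge100$ such that if $|\alpha|\le1/10$ and $\im(1/\alpha)\ge H/2$, then $f$ is not postcritically finite.
\end{lemma}

\begin{proof}
By \eqref{eq:V} and normality, there is a circle about $0$ on which $|V|\ge c$ and inside which $V$ has $O(1)$ zeros. The sum of the holomorphic indices of the fixed points inside it is
\[
\frac1{2\pi i}\oint\frac{du}{u(1-e^{2\pi iV(u)})}=O(1).
\]
The index at $0$ is $1/(1-e^{2\pi i\hat\alpha})$. Its real part is $-\im(1/\alpha)/2\pi+O(1)$. If $f$ is postcritically finite, every cycle with non-zero multiplier is repelling, so each of the other indices has real part less than $1/2$. Hence $\im(1/\alpha)\le C$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}\label{ss:proofB}
Let $f_\tau$ have a postcritical set $P$ of $N$ points. The origin is repelling, so $\tau=x-iy$ with $y>0$. We may assume that $y\le H$. Let $p/q$ be the last convergent of $x$ with $q^2y\le H$.

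We claim that $q^2y\ge1/H$. Suppose not. Either $x=p/q$, or the next denominator exceeds $\sqrt{H/y}$. In both cases $|qx-p|\le\sqrt{y/H}$. Also $qy\le\sqrt{y/H}$. Hence $|\omega|^2\le2y/H$, and
\[
|\alpha|^2\le\frac{2}{H^2},\qquad \im\frac1\alpha=\frac{y}{|\omega|^2}\ge\frac H2 .
\]
This contradicts Lemma~\ref{lem:horoball}.

It remains to show that $q\le CN$, and we may assume that $q$ is large. The parameter $\tau$ is admissible with $A=H+2$, and we use the chart for this value of $A$. Choose $\asymp q$ disjoint $\zeta$-disks of radius $\delta/2$ at depth $4C_0\delta$. Each contains a Euclidean disk of radius $c\ell$ about its center. By Theorem~\ref{thm:bounds}(1), the hyperbolic metric of $\C\setminus P$ has density at least $c/\ell$ there. The total hyperbolic area is $2\pi(N-1)$, so $q\le CN$. Therefore $y\ge1/(Hq^2)\ge c/N^2$. \qed

\section{Varying the rotation number}\label{sec:varying}

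\subsection{Harmonicity of the size}

\begin{proposition}\label{prop:harmonic}
There is a constant $c_0\le1/10$ with the following property. For every level and every $\theta$ in its cylinder, there is a holomorphic function $\sigma$ on $\D(\theta,c_0\delta^2)$ such that the point $\sigma(\tau)$ of the $\zeta$-plane has depth between $2C_0\delta$ and $C\delta$. In particular, $\rho:=-2\pi\im\sigma$ is harmonic and
\[
R(\tau)=\rho(\tau)+O(\delta).
\]
\end{proposition}

\begin{proof}
When $q$ is bounded, a constant function will do. Let $q$ be large.

By Theorem~\ref{thmB}, the points $z_1,\dots,z_{4q}$ remain distinct for $|\tau-\theta|<c\delta^2$. By S\l odkowski's theorem \cite{Sl91}, their motion extends to a holomorphic motion $\phi_\tau$ of $\C$ over this disk, with $\phi_\theta=\mathrm{id}$.

Let $K$ be a large constant, to be fixed below. In the chart of $f_\theta$, choose $w\notin P_{4q}$ of depth $K\delta$, and put $w_\tau=\phi_\tau(w)$. Since $w_\tau\notin P_{4q}$, the branches $f_\tau^{-j}$, $j\le2q$, at $w_\tau$ can be defined by continuation in $\tau$. Let $\mathcal R(\tau)$ be the radius of the largest disk about $w_\tau$ to which $F_\tau^{-2}$ extends, and set
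\[
\Lambda(\tau)=\frac{\mathcal R(\tau)}{|G_\tau^{-1}(w_\tau)-w_\tau|}.
\]

\medskip\noindent\textbf{Claim.} \emph{If $c_0=c_0(K)$ is small, then $\Lambda(\tau)/\Lambda(\theta)\in[1/4,4]$ on $\D(\theta,c_0\delta^2)$.}

\medskip
Let $x,x'\in P_{3q}$ be the two points that Theorem~\ref{thm:bounds}(1) provides near $w$. Conjugate $f_\tau$ by an affine map, depending holomorphically on $\tau$, so that $\phi_\tau$ fixes $x$ and $x'$. This does not change $\Lambda$.

For $z\neq x,x'$, the function $\tau\mapsto\phi_\tau(z)$ omits $x$ and $x'$. So does $\tau\mapsto G_\tau^{-1}(w_\tau)$, because $G_\tau(x)$ and $G_\tau(x')$ lie in $P_{4q}$. Apply the Schwarz lemma in $\C\setminus\{x,x'\}$. For small $c_0$, all these functions move by a small fraction of $\ell(w)$, provided that $|z-w|\le3\mathcal R(\theta)$. Here we use that $\mathcal R(\theta)\le L(K)\ell(w)$, by Lemma~\ref{lem:max}. In particular, the denominator of $\Lambda$ changes by a factor of at most $2$.

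The isotopy $\phi_\tau$ carries the critical values of $F_\theta^2$ to those of $F_\tau^2$, so it preserves monodromy. Hence $F_\theta^{-2}$ extends to a simply connected domain $\Omega\ni w$ if and only if $F_\tau^{-2}$ extends to $\phi_\tau(\Omega)$. So $\mathcal R$ also changes by a factor of at most $2$. This proves the claim.

Now move $\tau$ along a radius starting at $\theta$, and let $b_\tau$ be the depth of $w_\tau$ in the chart of $f_\tau$. It is a continuous function of $\tau$. As long as $b_\tau\ge2C_0\delta$, the continued branches are those of the chart, and $|G_\tau^{-1}(w_\tau)-w_\tau|\asymp\ell(w_\tau)$. Then \eqref{eq:koebe}, applied to $\{b>C_0\delta\}$, and Lemma~\ref{lem:max} give
\[
\Lambda(\tau)\ge c\,b_\tau/\delta,\qquad\text{and}\qquad \Lambda(\tau)\le C\,L(K')\ \text{ if }b_\tau\le K'\delta ,
\]
with $c$ and $C$ independent of $K$ and $K'$. Fix $K$ so that $cK/4>CL(3C_0)$. By the claim, $b_\tau$ can never fall to $3C_0\delta$, and it stays below $4CL(K)\delta/c$. We take $\sigma(\tau)=\zeta_\tau(w_\tau)$.
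\end{proof}

\subsection{The parabolic multiplicity}\label{ss:mult}
Apply Proposition~\ref{prop:harmonic} with $\theta=p/q$, and use the resulting $\sigma$ in \S\ref{ss:renorm}. Then $\Phi$ depends holomorphically on $\alpha$ for $|\alpha|<c_0$, and
\begin{equation}\label{eq:Vexp}
V(u,\alpha)=\hat\alpha+a(\alpha)u+O(u^2)
\end{equation}
is holomorphic in both variables.

\begin{lemma}\label{lem:simple}
We have $|a(0)|\asymp1$.
\end{lemma}

\begin{proof}
The upper bound follows from \eqref{eq:V}. Suppose that $a(0)\to0$ along a sequence of levels, and let $V_\infty$ be a limit of $V$. By \eqref{eq:V}, $V_\infty(\cdot,0)$ is not identically zero. So for some $m\ge2$ and $a_m\ne0$,
\[
V_\infty(u,\alpha)=\alpha+a_mu^m+O\big(|\alpha|^2+|\alpha u|+|u|^{m+1}\big).
\]
Take $\alpha=-i\eta$ with $\eta>0$ small. Then $V_\infty$ has $m$ simple zeros, with $a_mu^m\sim-\alpha$. The corresponding multipliers are $1-2\pi m\eta(1+o(1))$, so these fixed points are attracting. They persist far along the sequence.

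Lift two of them to the $\Phi$-plane with real parts at most $1/2$ apart. We obtain distinct attracting fixed points $w_1,w_2$ of $F$ with $|\zeta(w_1)-\zeta(w_2)|\le0.7\,\delta$. By \eqref{eq:rot}, each $f^j$ with $0<j<q$ moves $w_1$ by at least $0.8\,\delta$ in $\C/\Z$. So $w_1$ and $w_2$ belong to different attracting cycles. This is impossible for a unicritical polynomial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
By \eqref{eq:Vexp} and Lemma~\ref{lem:simple}, for $0<|\alpha|\le c$ the function $V$ has a zero at $u=-\alpha/a(0)+O(\alpha^2)$. It corresponds to a cycle of period $q$ whose multiplier is $\mu=1-2\pi i\alpha+O(\alpha^2)$. Thus $|\mu|^2=1+4\pi\im\alpha+O(|\alpha|^2)$, which is less than $1$ on a disk $|\alpha+ic'|<c'$.
\end{proof}

\section{Crossing a large partial quotient}\label{sec:crossing}

Fix a level $(p'/q',p/q)$. Let $\sigma$, $\rho$, $\Phi$ and $V$ be as in \S\ref{ss:mult}. We will compare its chart with that of a level $(p/q,\tilde p/\tilde q)$, which may lie on either side of $p/q$. Objects attached to the second level carry a tilde.

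\begin{proposition}\label{prop:cross}
There are constants $M$ and $c_1$ with the following property. On the two sectors $\{0<|\alpha|<c_1,\ |\arg(\pm\alpha)|<1/10\}$ there is a harmonic function
\begin{equation}\label{eq:g}
g(\alpha)=-\log|a(0)|+O\big(|\alpha|\log|\alpha|^{-1}\big)
\end{equation}
such that, if $\tilde q\ge Mq$ and $\tau$ is within $\tilde\delta^2/10$ of the cylinder of $(p/q,\tilde p/\tilde q)$, then
\[
\tilde R(\tau)=\rho(\tau)+\delta\big(\log|\alpha|+g(\alpha)\big)+O(\tilde\delta).
\]
\end{proposition}

For such $\tau$ we have $|\omega|\asymp\tilde\delta$ and $|\alpha|\asymp q/\tilde q$, and $\alpha$ lies in one of the sectors. The second chart is defined by the differential
\[
\tilde Q=\pi^{-2}\sin^2(\pi\omega)\,Q_F ,
\]
which does not involve $\tilde q$. Let $s$ be large and $\alpha$ small. On $\{b\ge s\delta\}$, formula \eqref{eq:QH} shows that $\tilde Q$ has a single valued square root
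\begin{equation}\label{eq:sqrt}
\tilde Q^{1/2}=\frac{\sin\pi\omega}{\sin\pi v}\,(1+v')^{1/2}\Big(1+O\big(|v|^2/b^2\big)\Big)\,d\zeta ,
\end{equation}
and that this is as close as we wish to $(\omega/v)\,d\zeta$ in ratio.

\subsection{The second chart reaches bounded depth}

\begin{lemma}\label{lem:reach}
If $s$ and $M$ are large enough, then $\{\tilde b\ge4C_0\tilde\delta\}$ is not contained in $\{b>s\delta\}$.
\end{lemma}

\begin{proof}
Suppose that it is. Pick $w$ with $\tilde b(w)=6C_0\tilde\delta$ and put $w_j=f^{-j}(w)$ for $0\le j\le3\tilde q$. By \eqref{eq:rot}, the $\tilde\zeta$-disks of radius $\tilde\delta$ about the $w_j$ lie in $\{\tilde b\ge4C_0\tilde\delta\}$ and have bounded overlap. By \eqref{eq:sqrt} and the Koebe theorem, their images in the coordinate $\zeta$ contain disks of radius $\asymp|v(w_j)|$. Integrating $b^{-2}$ over these disks gives
\[
\sum_j\frac{|v(w_j)|^2}{b(w_j)^2}\le C\int_{s\delta}^\infty\frac{db}{b^2}=\frac{C}{s\delta}.
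\]
By \eqref{eq:rot} and \eqref{eq:v}, any $q$ consecutive terms are comparable. Hence
\begin{equation}\label{eq:sum}
\sum_{0\le i\le2\tilde q/q}\frac{|v(w_{iq})|^2}{b(w_{iq})^2}\le\frac Cs .
\end{equation}

Consider the metric $|\tilde Q|^{1/2}/\tilde\delta\asymp|d\zeta|/|v|$ on $\{b\ge s\delta/2\}$. Fix a large number $T$, and then take $s$ and $M$ large in terms of $T$. We have $v=O(\delta)$ and $v'=O(s^{-2})$. So on the ball of radius $2T$ about $w_{iq}$, both $|v|$ and $b$ are comparable to their values at the center. By \eqref{eq:cr} and \eqref{eq:pull}, the map $F^{-1}$ expands the metric there by a factor of at most $1+O(|v|^2/b^2)$. By \eqref{eq:sum}, the product of these factors is less than $2$.

It follows that the maps $F^{-i}$, $i\le2\tilde q/q$, are defined on the ball of radius $T$ about $w$, with values in $\{b\ge s\delta/2\}$. So $f^{-2\tilde q}$ is defined on this ball, which contains $\D(w,cT\tilde\ell(w))$. For large $T$, this contradicts Lemma~\ref{lem:max} at the second level.
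\end{proof}

\subsection{Proof of Proposition~\ref{prop:cross}}

\medskip\noindent\textbf{Step 1: the function $g$.}
Let $t_1$ be a large constant. Choose $\Phi_\pm$ with $\im\Phi_\pm=t_1$, $|\re\Phi_\pm|\le1/2$ and $\pm a(0)e^{2\pi i\Phi_\pm}>0$. Let
\[
\Sigma_\pm=\{|\re(\Phi-\Phi_\pm)|\le1/20,\ \im\Phi\ge t_1\}.
\]
Take $\alpha$ in the sector with the same sign, and write $a=a(\alpha)$. If $c_1$ is small, the arguments of $\hat\alpha$ and $au$ differ by less than $1/2$ on $\Sigma_\pm$. By \eqref{eq:Vexp} and Lemma~\ref{lem:simple},
\begin{equation}\label{eq:cone}
|V|\asymp|\alpha|+|u|,\qquad V=(\hat\alpha+au)(1+O(|u|)),\qquad|\arg(\hat\alpha/V)|<0.6 .
\end{equation}

We rewrite \eqref{eq:sqrt} in the coordinate $\Phi$. By \eqref{eq:cr}, passing from $(1+v')^{1/2}d\zeta/v$ to $(1+dV/d\Phi)^{1/2}d\Phi/V$ costs a factor $1+O(|V|^2/t^2)$. Also $dV/d\Phi=O(|u|)$, and
\[
\frac{\sin\pi\omega}{\pi\omega}\cdot\frac{\pi v}{\sin\pi v}=1+O(|v^2-\omega^2|)=1+O\big(|u|+|V|^2/t^2\big).
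\]
Therefore, on $\Sigma_\pm$,
\begin{equation}\label{eq:dzeta}
\tilde Q^{1/2}=\hat\eps\,\frac{\hat\alpha}{\hat\alpha+au}\Big(1+O\big(|u|+|\alpha|^2/t^2\big)\Big)\,d\Phi .
\end{equation}

Let $\Theta$ be the primitive of $\tilde Q^{1/2}$ on $\Sigma_\pm$ with $\Theta-\zeta\to0$ as $t\to\infty$. It is holomorphic in $\alpha$. Since $|u|=e^{-2\pi t}$,
\[
\int_{t_1}^\infty\frac{|\alpha|}{|\alpha|+|u|}\Big(|u|+\frac{|\alpha|^2}{t^2}\Big)dt=O\big(|\alpha|\log|\alpha|^{-1}\big).
\]
By \eqref{eq:Phi}, we have $\zeta-\sigma-\hat\eps\Phi\to0$ as $t\to\infty$. So integrating \eqref{eq:dzeta} gives
\[
\Theta=\sigma+\hat\eps\Big(\Phi-\frac1{2\pi i}\log\Big(1+\frac{au}{\hat\alpha}\Big)+O\big(|\alpha|\log|\alpha|^{-1}\big)\Big).
\]
At $\Phi_\pm$, the quantity $2\pi i\Phi-\log(1+au/\hat\alpha)$ has bounded imaginary part and real part $\log|\alpha/a(0)|+O(|\alpha|)$. Define $g$ by
\[
-2\pi\im\Theta(\Phi_\pm)=\rho+\delta\big(\log|\alpha|+g(\alpha)\big).
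\]
Then $g$ is harmonic. It satisfies \eqref{eq:g} because $\hat\eps=\delta(1+O(\alpha))$.

\medskip\noindent\textbf{Step 2: a point of the second chart.}
Fix $s\gg t_1$, and then $M$ so large that $|\alpha|\ll e^{-2\pi s}$. Let $w$ maximize $\tilde b$ on the curve $\{b=s\delta\}$. By Lemma~\ref{lem:reach}, $\tilde b(w)\ge4C_0\tilde\delta$. By the maximum principle,
\[
\{\tilde b>\tilde b(w)\}\subset\{b>s\delta\}.
\]
Hence $d\tilde\zeta/d\zeta>0$ at $w$. Moreover, $w$ is joined to $0$ by a path in $\tilde U\cap\{b\ge s\delta\}$. Along this path, $d\tilde\zeta$ is given by \eqref{eq:sqrt}, and the inverse branches of the two charts agree. In particular, $\arg(v(w)/\omega)$ is small.

By \eqref{eq:rot}, there is a $j$ with $0\le j<q$ such that $w'=f^{-j}(w)$ satisfies
\[
|\re(\Phi(w')-\Phi_\pm)|\le0.6,\qquad \im\Phi(w')=s+O(1).
\]
The image of the path joins $w'$ to $0$ within both charts, so $d\tilde\zeta$ is given by \eqref{eq:sqrt} near $w'$ too. By \eqref{eq:v}, $\arg(V/\hat\alpha)$ is small at $w'$. There $|\alpha|\ll|u|\ll1$, so $V$ is close to $au$ in ratio. It follows that $\Phi(w')\in\Sigma_\pm$.

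\medskip\noindent\textbf{Step 3: the size.}
By \eqref{eq:cone} and \eqref{eq:dzeta}, $\tilde b$ increases along the vertical half-line above $\Phi(w')$. So this half-line stays in $\tilde U$, and $\tilde\zeta=\Theta$ on it. On the segment from $\Phi(w')$ to $\Phi_\pm$ we have $|u|\asymp1$, and hence $|d\Theta/d\Phi|\asymp\delta|\alpha|\asymp\tilde\delta$. Thus
\[
\tilde\zeta(w')=\Theta(\Phi_\pm)+O(\tilde\delta),\qquad \tilde\ell(w')\asymp\ell(w').
\]
By \eqref{eq:koebe}, the branch $F^{-2}$ extends to the disk about $w'$ of radius $\tilde b(w')\tilde\ell(w')/2\tilde\delta$. Lemma~\ref{lem:max} at the first level then gives $\tilde b(w')=O(\tilde\delta)$. Finally,
\[
\tilde R=2\pi\tilde b(w')-2\pi\im\tilde\zeta(w')=-2\pi\im\Theta(\Phi_\pm)+O(\tilde\delta). \qed
\]

\section{H\"older continuity}\label{sec:holder}

We now sum the preceding estimates over all levels. We enlarge $M$ so that $\tilde q\ge Mq$ implies $|\alpha|\le\min(c_0,c_1)/10$ in Proposition~\ref{prop:cross}. Since $g$ is harmonic, \eqref{eq:g} gives
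\begin{equation}\label{eq:gradg}
|\nabla g(\alpha)|\le C\log|\alpha|^{-1}\qquad\text{for }|\alpha|\le c_1/2,\ |\arg(\pm\alpha)|\le1/20 .
\end{equation}

\subsection{The gradient of the size}

\begin{lemma}\label{lem:grad}
The function $\rho$ of Proposition~\ref{prop:harmonic} satisfies $|\nabla\rho|\le Cq$ on $\D(\theta,c_0\delta^2/2)$. Consequently, $R$ has oscillation $O(\delta)$ on the cylinder.
\end{lemma}

\begin{proof}
Let the given level be the $n$th, with denominators $q_0\le\dots\le q_n=q$. The point $\theta$ lies in the cylinders of all the levels $k\le n$. Let $\rho_k$ be the harmonic function at level $k$ based at $\theta$, and let $\Gamma_k$ be the supremum of $|\nabla\rho_k|$ on $\D(\theta,c_0/2q_k^2)$. Clearly $\Gamma_0\le C$. We claim that
\[
\Gamma_{k+1}\le\Gamma_k+Cq_{k+1}.
\]

If $q_{k+1}<Mq_k$, then Corollary~\ref{cor:compare}(1) shows that the harmonic function $\rho_{k+1}-\rho_k$ is $O(1/q_{k+1})$ on $\D(\theta,c_0/q_{k+1}^2)$. Its gradient on the half-size disk is therefore $O(q_{k+1})$.

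Suppose that $q_{k+1}\ge Mq_k$, and let $\rho_*$ be the function at level $k$ based at $p_k/q_k$. The difference $\rho_*-\rho_k$ is harmonic and $O(1/q_k)$ on $\D(\theta,c_0/2q_k^2)$. So its gradient near $\theta$ is $O(q_k)$. By Proposition~\ref{prop:cross}, the harmonic function
\[
\rho_{k+1}-\rho_*-\frac{\log|\alpha|+g(\alpha)}{q_k},\qquad \alpha=q_k^2(\tau-p_k/q_k),
\]
is $O(1/q_{k+1})$ on $\D(\theta,c_0/q_{k+1}^2)$. So its gradient on the half-size disk is $O(q_{k+1})$. By \eqref{eq:gradg}, the last term has gradient $O(q_k/|\alpha|)=O(q_{k+1})$ with respect to $\tau$. The claim follows.

The denominators grow geometrically, so $\Gamma_n\le Cq_n$. The cylinder has length at most $\delta^2$ and is covered by a bounded number of these disks. This gives the last assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}
On the cylinder of the $n$th level, put
\[
B_n(\theta)=\sum_{k<n}\beta_{k-1}\log\frac{\beta_{k-1}}{\beta_k}.
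\]
For $k<n$ we have $\beta_k\asymp1/q_{k+1}$ there, so the $k$th term has derivative $O(q_{k+1})$. Hence
\begin{equation}\label{eq:Bn}
|B_n'|\le Cq_n .
\end{equation}
At a rational $p/q$, the two levels ending in $p/q$ give the same value of $B_n$. Indeed, the longer expansion adds only a term with $\beta_{k-1}=\beta_k$.

Write $q=q_n$, $\delta=1/q$, $\lambda=q_{n-1}/q_n$ and $\alpha=q^2(\theta-p_n/q_n)$. Then $\beta_n=\delta|\alpha|$ and $\beta_{n-1}=\delta(1-\lambda|\alpha|)$. So
\begin{equation}\label{eq:term}
\beta_{n-1}\log\frac{\beta_{n-1}}{\beta_n}=\delta\big(-\log|\alpha|+e(|\alpha|)\big),\qquad e(x)=\lambda x\log x+(1-\lambda x)\log(1-\lambda x).
\end{equation}

Let $\theta$ be a Brjuno number. By Corollary~\ref{cor:compare}(1), Proposition~\ref{prop:cross} and \eqref{eq:term}, the quantity $R_n+B_n$ changes by $O(1/q_n)$ when $n$ increases by one. By Corollary~\ref{cor:compare}(2), it converges to $\Upsilon(\theta)$. Thus
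\begin{equation}\label{eq:tail}
\Upsilon(\theta)=R_n(\theta)+B_n(\theta)+O(1/q_n).
\end{equation}

\medskip\noindent\textbf{Claim.} \emph{If two Brjuno numbers $\theta,\theta'$ lie in the same cylinder of the $n$th level, and $q_{n+1}(\theta),q_{n+1}(\theta')\ge N$, then}
\[
|\Upsilon(\theta)-\Upsilon(\theta')|\le C|\theta-\theta'|^{1/2}+C/N .
\]
\emph{Moreover, $\Upsilon$ has a two-sided limit at every rational.}

\medskip
If $N<Mq$, the inequality follows from \eqref{eq:tail}, \eqref{eq:Bn} and Lemma~\ref{lem:grad}. Otherwise, apply \eqref{eq:tail} at level $n+1$, together with Proposition~\ref{prop:cross} and \eqref{eq:term}. The terms $\log|\alpha|$ cancel, and we obtain
\[
\Upsilon(\theta)=\gamma(\theta)+O(1/q_{n+1}),\qquad \gamma=\rho+B_n+\delta\big(g(\alpha)+e(|\alpha|)\big),
\]
where $\rho$ is based at $p_n/q_n$. By Lemma~\ref{lem:grad}, \eqref{eq:Bn} and \eqref{eq:gradg},
\[
|d\gamma/d\alpha|\le C\delta\log|\alpha|^{-1}\le C\delta|\alpha|^{-1/2}.
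\]
Therefore $|\gamma(\theta)-\gamma(\theta')|\le C\delta|\alpha-\alpha'|^{1/2}=C|\theta-\theta'|^{1/2}$, which proves the inequality.

Proposition~\ref{prop:cross}, applied to a single level, covers both sides of $p/q=p_n/q_n$. So $\Upsilon$ tends from both sides to
\[
\rho(p/q)+B_n(p/q)-\delta\log|a(0)| .
\]
This completes the proof of the claim.

Now let $\theta,\theta'$ be Brjuno numbers with $\eta=|\theta-\theta'|\in(0,1]$, and put $N=\lfloor\eta^{-1/2}\rfloor$. Consecutive Farey fractions of order $N$ are at least $\eta$ apart, so at most one lies between $\theta$ and $\theta'$. Since $\Upsilon$ has a limit at that fraction, it suffices to treat two points at distance at most $\eta$ in a single Farey interval.

Let its endpoints be $p/q$ and $\hat p/\hat q$ with $q\le\hat q$, so that $\hat q\ge N/2$. If $\hat q=1$, take $p/q$ to be the left endpoint. The interval lies in the cylinder of a level ending in $p/q$, and for every irrational in it the next denominator is at least $\hat q$. By the claim, the two values of $\Upsilon$ differ by at most $C\eta^{1/2}+2C/N\le C'\eta^{1/2}$. As $\Upsilon$ is $1$-periodic, this proves the theorem. \qed

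\appendix
\section{Two classical tools}

\subsection{Supported points}
Let $X\subset\C$ be finite. For $w\in X$, let $d_w$ be the distance from $w$ to $X\setminus\{w\}$. Given $\eta\in(0,1)$ and $s\ge2$, call $w$ \emph{$(\eta,s)$-supported} if for every $x\in\C$ the set
\[
X\cap\D(w,d_w/\eta)\setminus\D(x,\eta d_w)
\]
has at least $s$ points.

\begin{lemma}[{\cite[Lemma 2.3]{BS01}}]\label{lem:BS}
The number of $(\eta,s)$-supported points of $X$ is at most $C(\eta)|X|/s$.
\end{lemma}

\subsection{Fatou coordinates}
The following construction is standard \cite{Y95,Sh00}. We indicate where the normalization at infinity comes from.

\begin{lemma}\label{lem:fatou}
Let $T(\xi)=\xi+1+e(\xi)$ be holomorphic on $\{\im\xi>1+|\re\xi|/3\}$, with $|e(\xi)|\le K(\im\xi)^{-2}$. Then there is a univalent map $\Phi$ on $\{\im\xi>C(K)+|\re\xi|\}$ such that
\[
\Phi\circ T=\Phi+1,\qquad \Phi(\xi)=\xi+O(1/\im\xi),\qquad \Phi'(\xi)=1+O((\im\xi)^{-2}).
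\]
If $T$ depends holomorphically on a parameter, so does $\Phi$.
\end{lemma}

\begin{proof}
For $t_0$ large, the map $h(x+it)=x+it+xe(it)$ sends $\{0\le x\le1,\ t\ge t_0\}$ diffeomorphically onto a fundamental half-strip of $T$. It satisfies $h(1+it)=T(h(it))$. Its Beltrami coefficient $\mu$ is $O(t^{-2})$. Regard $\mu$ as a coefficient on $\C/\Z$, extended by zero.

Solve the Beltrami equation by the Neumann series, using the periodic Cauchy kernel $\cot\pi\xi+i$. This kernel is bounded at $-i\infty$ and decays exponentially at $+i\infty$, and its derivative decays exponentially at both ends. So the solution $\psi$ has $\bar\partial\psi=O(t^{-2})$ in $L^4$ on bands of unit height, and $\psi(\xi)=\xi+O(1/t)$.

Put $\Phi=\psi\circ h^{-1}$ and extend it by the functional equation. A point of height $t$ in a slightly wider cone is reached in $O(t)$ steps, each with error $O(t^{-2})$. So $\Phi=\xi+O(1/t)$ there. The Cauchy estimate gives the bound on $\Phi'$, and univalence follows since the cone is convex.

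Both $h$ and $\mu$, and hence $\psi$, depend holomorphically on the parameter. Differentiating $\Phi\circ h=\psi$ with respect to the conjugate of the parameter shows that $\Phi$ does too.
\end{proof}

\begin{thebibliography}{MMY97}

\bibitem[BC04]{BC04} X.~Buff and A.~Ch\'eritat. Upper bound for the size of quadratic Siegel disks. \emph{Invent. Math.}, 156:1--24, 2004.

\bibitem[BC06]{BC06} X.~Buff and A.~Ch\'eritat. The Brjuno function continuously estimates the size of quadratic Siegel disks. \emph{Ann. Math.}, 164:265--312, 2006.

\bibitem[Brj71]{Br71} A.~Brjuno. Analytic form of differential equations. \emph{Trudy Moskov. Mat. Ob\v s\v c.}, 25:119--262, 1971.

\bibitem[BS01]{BS01} I.~Benjamini and O.~Schramm. Recurrence of distributional limits of finite planar graphs. \emph{Electron. J. Probab.}, 6, no.~23, 2001.

\bibitem[CC15]{CC15} D.~Cheraghi and A.~Ch\'eritat. A proof of the Marmi--Moussa--Yoccoz conjecture for rotation numbers of high type. \emph{Invent. Math.}, 202:677--742, 2015.

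\bibitem[Ch\'e08]{Ch08} A.~Ch\'eritat. \emph{Sur l'implosion parabolique, la taille des disques de Siegel et une conjecture de Marmi, Moussa et Yoccoz}. Habilitation thesis, Toulouse, 2008.

\bibitem[CLM22]{CL22} A.~Ch\'eritat and D.~Le~Meur. Horn maps of holomorphic functions locally pseudo-conjugate on their parabolic basins, 2022. arXiv:2210.11211.

\bibitem[DL22]{DL22} D.~Dudko and M.~Lyubich. Uniform a priori bounds for neutral renormalization, 2022. arXiv:2210.09280.

\bibitem[DLL26]{DLL26} D.~Dudko, W.~R.~Lim, and M.~Lyubich. Rigidity of the attractor of neutral renormalization, 2026. arXiv:2609.37383.

\bibitem[DLS20]{DLS20} D.~Dudko, M.~Lyubich, and N.~Selinger. Pacman renormalization and self-similarity of the Mandelbrot set near Siegel parameters. \emph{J. Amer. Math. Soc.}, 33:653--733, 2020.

\bibitem[DLZ26]{DLZ26} D.~Dudko, Y.~Luo, and R.~Zhang. Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials, 2026. arXiv:2610.37468.

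\bibitem[IS08]{IS08} H.~Inou and M.~Shishikura. The renormalization for parabolic fixed points and their perturbation. Manuscript, 2008.

\bibitem[Kap21]{Ka21} A.~Kapiamba. An optimal Yoccoz inequality for near-parabolic quadratic polynomials. Preprint, 2021.

\bibitem[Lim23]{Lim23} W.~R.~Lim. A priori bounds and degeneration of Herman rings with bounded type rotation number, 2023. arXiv:2302.07794.

\bibitem[MMY97]{MMY97} S.~Marmi, P.~Moussa, and J.-C.~Yoccoz. The Brjuno functions and their regularity properties. \emph{Comm. Math. Phys.}, 186:265--293, 1997.

\bibitem[Shi00]{Sh00} M.~Shishikura. Bifurcation of parabolic fixed points. In \emph{The Mandelbrot Set, Theme and Variations}, pages 325--363. Cambridge University Press, 2000.

\bibitem[S\l o91]{Sl91} Z.~S\l odkowski. Holomorphic motions and polynomial hulls. \emph{Proc. Amer. Math. Soc.}, 111:347--355, 1991.

\bibitem[Yoc95]{Y95} J.-C.~Yoccoz. Th\'eor\`eme de Siegel, nombres de Bruno et polyn\^omes quadratiques. \emph{Ast\'erisque}, 231:3--88, 1995.

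\bibitem[Zha11]{Z11} G.~Zhang. All bounded type Siegel disks of rational maps are quasi-disks. \emph{Invent. Math.}, 185:421--466, 2011.

\end{thebibliography}

\end{document}
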